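\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\nA}{\mathbb A}\newcommand{\nC}{\mathbb C}\newcommand{\nZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}\newcommand{\fo}{\mathfrak o}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\begin{document}
\begin{center}
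{\Large\textbf{CLOZEL'S CONJECTURE ON RESTRICTION, INDUCTION AND TENSOR PRODUCT FOR SPLIT REDUCTIVE GROUPS}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.5cm}
\textbf{Abstract.}\quad Clozel conjectured that restriction, induction and tensor product carry unramified representations of Arthur type to representations whose unramified spectrum has a single $SL_2$-type. We prove this for every pair of split reductive groups over a number field at all but finitely many places, and for arbitrary embeddings of classical groups at every finite place. One formula gives the resulting type in all cases. Hendrickson's conjecture on odd orthogonal groups is a consequence.
\tableofcontents

\section{Introduction}
\subsection{Background}
Let $G$ be a split connected reductive group over a non-archimedean local field $F$ whose residue field has $q$ elements. The unramified irreducible representations $\pi(t)$ of $G(F)$ are indexed by Satake parameters $t$ in a maximal torus $\check T$ of the dual group $\check G$, taken modulo the Weyl group $W$. A nilpotent orbit $\cO\subset\check{\mathfrak g}$ determines a homomorphism $\psi:SL_2(\nC)\to\check G$, which we normalize so that
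$$\psi\big(\mathrm{diag}(q^{1/2},q^{-1/2})\big)=q^{\nu_\cO}\in\check T,\qquad \nu_\cO\text{ dominant}.$$
Thus $2\nu_\cO$ is the weighted Dynkin diagram of $\cO$. We say that $\pi(t)$ is of \textit{Arthur type} $\cO$ if $t$ is conjugate to $sq^{\nu_\cO}$, where $s$ lies in a compact subgroup of the centralizer of $\psi$. Such representations are unitary \cite{BM,BC13}. A unitary representation $\Pi$ will be said to \textit{have type} $\cO$ if every unramified irreducible representation weakly contained in $\Pi$ is of Arthur type $\cO$.

By the work of Burger, Li and Sarnak \cite{BLS,BS} and of Clozel and Ullmo \cite{CU}, restriction and induction preserve weak containment in the automorphic spectrum. Clozel \cite{Cl04,Cl07} applied this at two places at once, compared the outcome with Arthur's conjectures, and arrived at a local prediction.

\begin{conjecture}[Clozel]\label{clozel}
Let $H\subset G$ be split connected reductive groups. If $\pi$ is an unramified representation of $G(F)$ of Arthur type $\cO$, then $\pi|_{H(F)}$ has a type, and this type depends only on $\cO$. The same holds for unitary induction from $H$ to $G$ and for tensor products.
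\end{conjecture}

Venkatesh \cite{Ve} computed the types for Levi subgroups and tensor products of $GL_n$; see also Lapid and Rogawski \cite{LR}. Hendrickson \cite{He} treated seven families of operations involving symplectic and even orthogonal groups, by Mackey theory, theta lifting and Arthur's classification. His formulas have several exceptional cases, and he left the odd orthogonal groups as a conjecture. We know of no earlier result, or conjectural formula, for a general pair $H\subset G$. Our aim is to treat all pairs together.

\subsection{The general case}
Let $H\subset G$ be split connected reductive groups over a number field $\Bbbk$. Choose split maximal tori $T_H\subset T_G$ and positive roots for each group, with half-sums $\rho_H$ and $\rho_G$. Let $\fa_H\subset\fa_G$ be the real spans of the cocharacter lattices. For $x\in\fa_H$, write $x^H$ and $x^G$ for the dominant conjugates of $x$ under the two Weyl groups.

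Put $(J,J')=(G,H)$ for restriction and $(J,J')=(H,G)$ for induction, so that the operation goes from $J$ to $J'$. Given a nilpotent orbit $\cO$ for $\check J$, set $\nu=\nu_\cO$ and impose on $\mu\in\fa_{J'}^*$ the inequalities
\begin{align}
\la\rho_H-\mu,x^H\ra&\le\la\rho_G-\nu,x^G\ra\quad\text{for all }x\in\fa_H&&\text{(restriction)},\label{R}\\
\la\rho_H+\nu,x^H\ra&\le\la\rho_G+\mu,x^G\ra\quad\text{for all }x\in\fa_H&&\text{(induction)}.\label{I}
\end{align}
The solutions form a nonempty convex polyhedron. Let $\mu(\cO)$ be its shortest vector for a Weyl-invariant inner product.

\begin{theorem}[Main results]\label{main}
Consider restriction or induction for the pair $H\subset G$.
\begin{enumerate}[(1)]
\item There is a unique nilpotent orbit $\cO'$ for $\check J'$ with $\nu_{\cO'}=\mu(\cO)$.
\item For all but finitely many places $v$ of $\Bbbk$, the operation carries every unramified representation of $J(\Bbbk_v)$ of Arthur type $\cO$ to a representation of type $\cO'$ with nonempty unramified spectrum.
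\item Suppose that $G$ and $H$ are products of groups $GL_n$, $Sp_{2n}$ and $SO_n$, the embedding being arbitrary. Then the resulting representation has type $\cO'$ at every finite place.
\end{enumerate}
\end{theorem}

Parts (1) and (2) include the exceptional groups and assume none of Arthur's conjectures. Part (3) uses Arthur's classification \cite{Ar}, as does \cite{He}. The Ramanujan conjecture is not assumed anywhere. What remains of conjecture \ref{clozel} for a given non-classical pair is a finite set of places, which our method does not make explicit. At those places we prove only the upper bound of proposition \ref{A}. Archimedean places are not considered.

The diagonal embedding gives tensor products. We write $\mu\le\mu'$ if $\mu'-\mu$ is a nonnegative combination of positive roots.

\begin{corollary}[Tensor product]\label{tensor}
Let $\pi_1,\dots,\pi_r$ be unramified representations of $H(\Bbbk_v)$ of Arthur types $\cO_1,\dots,\cO_r$, with $v$ as in part (2) or (3) for $H\subset H^r$. Then $\pi_1\otimes\dots\otimes\pi_r$ has type $\cO'$, where $\nu_{\cO'}$ is the shortest vector $\mu$ with
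$$\mu\ge\nu_{\cO_1}+\dots+\nu_{\cO_r}-(r-1)\rho_H.$$
\end{corollary}

For instance, the minimal representation of $\mathsf E_8$ has $2\nu=2\rho-2\omega_4$ in Bourbaki's numbering. For its $r$-th tensor power we must add to $2\rho-2r\omega_4$ a nonnegative combination of simple roots so that the result is dominant and orthogonal to the roots used. This gives:
$$\begin{array}{c|c|c|c}
r&\text{combination added}&\text{weighted Dynkin diagram}&\text{type}\\\hline
2&\alpha_4&(2,1,1,0,1,2,2,2)&\mathsf E_7\\
3&2\alpha_4&(2,0,0,0,0,2,2,2)&\mathsf E_6\\
4&2\alpha_2+2\alpha_3+6\alpha_4+2\alpha_5&(0,0,0,0,0,0,2,2)&\mathsf D_4\\
5&10\omega_4-2\rho&(0,0,0,0,0,0,0,0)&0
\end{array}$$

For classical groups we record a type by its partition in the standard representation of the dual group. For $SO_n$ this is a partition of $2\lfloor n/2\rfloor$. Following \cite{Ve,He}, $\la m_i\ra$ denotes the partition obtained by keeping the positive $m_i$ and filling up with $1$'s. The next theorem is the conjecture of \cite[\S1.2]{He}. It was stated there with a warning that exceptional cases might occur, but there are none.

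\begin{theorem}[Odd orthogonal groups]\label{odd}
At every finite place, an unramified representation of Arthur type $\la\lambda_i\ra$, with largest part $\lambda_1$, behaves as follows.
\begin{enumerate}[(1)]
\item Induction from $GL_n$ to $SO_{2n+1}$ gives type $\la1,\dots,1\ra$.
\item Induction from $SO_{2n+1}$ to $GL_{2n+1}$ gives type $\la1,\dots,1\ra$.
\item Induction from $SO_a\times SO_b$ to $SO_{a+b}$, where $1\le a\le b$ and $\la\lambda_i\ra$ is the type on the factor $SO_b$, gives type $\la\lambda_i-a\ra$.
\item Restriction from $SO_{2n+1}$ to $GL_n$ gives type $\la\lambda_i-n\ra$.
\item Restriction from $GL_{2n+1}$ to $SO_{2n+1}$ gives type $\la2\lambda_1-2n-2\ra$.
\item Restriction from $SO_n$ to $SO_m$, $m<n$, gives type $\la\lambda_i+m-n\ra$.
\item On $SO_{2n+1}$, the tensor product with an unramified representation of Arthur type $\la\tau_j\ra$ has type $\la\lambda_i+\tau_j-2n\ra$.
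\end{enumerate}
\end{theorem}

The statements for full orthogonal groups follow by restricting to identity components.

\begin{remark}
Connectedness does matter in theorem \ref{main}. The partition $\la2,2\ra$ belongs to two orbits for $SO_4$, one in each simple factor. On a fixed Siegel Levi subgroup they restrict to the types $\la2\ra$ and $\la1,1\ra$. A representation of $O_4$ containing both therefore has a restriction with no single type.
\end{remark}

\subsection{Setting up the proof}
For $t\in\check T$, let $\re t\in\fa^*$ be the dominant conjugate of $\log_q|t|$. Let $A_\cO\subset\check T$ be the compact set of parameters of Arthur type $\cO$. For a parameter $t\in A_\cO$ of $J$, write $\Pi(t)$ for the restriction or induction of $\pi(t)$, and
$$\Sigma(t)=\{t':\pi(t')\prec\Pi(t)\},$$
where $\prec$ denotes weak containment. Let $K_H$ and $K_G$ be the groups of integral points of Chevalley models of $H$ and $G$. We will prove three propositions.

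\begin{proposition}\label{A}
Let $H\subset G$ be split over any non-archimedean local field, and let $t\in A_\cO$.
\begin{enumerate}[(a)]
\item Every $t'\in\Sigma(t)$ satisfies $\re t'\le\mu(\cO)$.
\item Suppose $K_H\subset K_G$. Then $\Sigma(t)$ is nonempty. If moreover $\re$ is constant on $\Sigma(q^\nu)$, then its value there is $\mu(\cO)$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{B}
For all but finitely many places of $\Bbbk$, we have $\re t'=\mu(\cO)$ for all $t\in A_\cO$ and $t'\in\Sigma(t)$.
\end{proposition}

\begin{proposition}\label{C}
Suppose that the conclusion of proposition \ref{B} holds over a $p$-adic field $F$. Then $\mu(\cO)=\nu_{\cO'}$ for some orbit $\cO'$, and $\Sigma(t)\subset A_{\cO'}$ for all $t\in A_\cO$.
\end{proposition}

An orbit is determined by its weighted Dynkin diagram, and $K_H\subset K_G$ at almost all places. So these propositions give parts (1) and (2) of theorem \ref{main}.

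Proposition \ref{A} is proved in section 3 with the spectral radius argument of Cowling, Haagerup and Howe \cite{CHH}. For the trivial representation and $\mu=0$, inequality (\ref{I}) is the temperedness criterion that Benoist and Kobayashi \cite{BK} found for real groups. Lutsko, Weich and Wolf \cite{LWW} gave related polyhedral bounds for locally symmetric spaces.

Proposition \ref{B} is proved in section 4. We run Clozel's two-place argument over a function field. There the theorems of L. and V. Lafforgue make the real part of a Satake parameter independent of the place, a fact already exploited by Sawin and Templier \cite{ST} and by Ciubotaru and Harris \cite{CH}. Motivic integration then carries the result to characteristic zero.

Proposition \ref{C} would follow from the Ramanujan--Arthur conjecture for the whole automorphic spectrum of a function field. Results on cusp forms have recently been announced \cite{Ra,OAI}, but we would need the residual spectrum too, and we do not use them. Instead, section 5 proves an integrality property of $\Sigma(t)$ locally, by a rank one analysis of orbits in the spirit of Sakellaridis \cite{Sa}. The idea of combining integrality with the classification of the spherical unitary dual comes from \cite{CH}. Section 6 treats the classical groups.

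We write $\fo$ for the ring of integers of $F$ and $\varpi$ for a uniformizer. Cocharacters of $T$ are viewed as characters of $\check T$, so coroots are roots of the dual group. A vector $\mu\in\fa^*$ is \textit{symmetric} if $-w_0\mu=\mu$; both $\rho$ and $\nu_\cO$ are symmetric, and $\nu_\cO\le\rho$. If $\mu'\le\mu$ are dominant, then $|\mu'|\le|\mu|$, with equality only if $\mu'=\mu$.

\section{Preliminary results}
\subsection{Parameters of Arthur type}
Let $Z_\cO$ be the set of $t\in\check T$ such that $\mathrm{Ad}(t)e=qe$ for some $e\in\cO$.

\begin{lemma}\label{Z}
The set $Z_\cO$ is Zariski closed and contains $A_\cO$. If $t\in Z_\cO$, then $|\re t|\ge|\nu_\cO|$, with equality only if $t\in A_\cO$.
\end{lemma}
\begin{proof}
The $q$-eigenspace of $\mathrm{Ad}(t)$ is the sum of the root spaces with $\beta(t)=q$. Hence $Z_\cO$ is a finite union of sets defined by such equations. It clearly contains $A_\cO$. By the equivariant Jacobson--Morozov theorem \cite[\S2]{KL}, any $t\in Z_\cO$ is conjugate to $sq^\epsilon q^{\nu_\cO}$, where $s$ is compact, $\epsilon$ is hyperbolic, and $s,\epsilon$ commute with each other and with $\psi$. For an invariant form $\epsilon$ is orthogonal to the image of $d\psi$, so $|\re t|^2=|\nu_\cO|^2+|\epsilon|^2$.
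\end{proof}

\begin{proposition}\label{integral}
Let $\pi(t)$ be unitary. Suppose that every coroot $\beta$ with $\beta(t)\in\mathbb R_{>0}$ satisfies $\beta(t)\in q^\nZ$. Then $\pi(t)$ is of Arthur type.
\end{proposition}
\begin{proof}
Write $t=sq^\mu$ with $s$ compact, and let $\mathfrak l=\check{\mathfrak g}^s$. By the reduction to real infinitesimal character \cite{BM,BC13}, $\mu$ is a unitary spherical parameter for the graded Hecke algebra of $\mathfrak l$. In particular $\mu\in[\mathfrak l,\mathfrak l]$. By hypothesis the roots of $\mathfrak l$ are integral on $\mu$. We must show that $2\mu$ is the neutral element of an $\mathfrak{sl}_2$-triple in $\mathfrak l$, and we may assume that $\mathfrak l$ is simple.

Recall that every simple root is at most $1$ on a dominant real unitary spherical parameter. Otherwise, let $\omega$ be the corresponding fundamental coweight and add positive multiples of $\omega-w_0\omega$. The long intertwining operator has constant rank along this ray, so the whole ray is unitary, whereas unitary parameters are bounded.

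Choose $e$ generic in the $1$-eigenspace of $\ad\mu$. Complete it to a triple $(e,h,f)$ such that $\mu=h/2+\epsilon$ with $\epsilon$ in the centralizer $\mathfrak z$ of the triple. The classification of the spherical unitary dual (\cite[Theorem 1.3]{BC09}, together with \cite{Ba,Ci}) includes the following statement. Unless $e$ has type $4\mathsf A_1$ in $\mathfrak l=\mathsf E_8$, the element $\epsilon$ lies in the $0$-complementary series of $\mathfrak z$. That is, it is a unitary spherical parameter for $\mathfrak z$, so lies in $[\mathfrak z,\mathfrak z]$, and no root of $\mathfrak z$ takes the value $1$ on it. Now $\ad\epsilon=\ad\mu$ on $\mathfrak z$. After making $\epsilon$ dominant, the simple roots of $\mathfrak z$ therefore take integer values in $[0,1)$ on it, and $\epsilon=0$.

The excluded case does not occur. If $\mathfrak l=\mathsf E_8$ and $\mu\ne0$ is dominant, then the simple roots take the values $0$ and $1$ on $\mu$. So the $1$-eigenspace generates the nilradical of a proper parabolic subalgebra, which in $\mathsf E_8$ is not abelian. The eigenspace thus contains a regular nilpotent element of a subalgebra of type $\mathsf A_2$, and so $(\ad e)^4\ne0$. But $(\ad e)^4=0$ on the orbit $4\mathsf A_1$.
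\end{proof}

The next lemma says that a generic Arthur parameter nearly has the same integrality property on the whole coroot lattice. Call a simple factor \textit{special} for $\cO$ if it has type $\mathsf F_4$, $\mathsf E_7$ or $\mathsf E_8$ and $2\nu_\cO\le\rho$ on that factor.

\begin{lemma}\label{generic}
The following holds for $t$ in a dense subset of $A_\cO$. If $y$ lies in the coroot lattice and $y(t)\in\mathbb R_{>0}\setminus q^\nZ$, then $y$ has nonzero components in at least two special factors.
\end{lemma}
\begin{proof}
Let $C$ be the centralizer of $\psi$, let $s_0\in C$ be compact, and let $S$ be a maximal torus of $Z_C(s_0)^\circ$, with compact form $S_c$. We may assume that $s_0$ and $S$ lie in $\check T$. Let $Q$ be the coroot lattice and $\Lambda\subset Q$ the subgroup trivial on $S$. For $s$ in a dense subset of $s_0S_c$, no $y\in Q\setminus\Lambda$ takes a root of unity as its value at $s$. Fix such an $s$ and put $t=sq^{\nu_\cO}$.

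Set $\varepsilon=\psi(-1)$, $L=Z(s)^\circ$ and $L'=Z(s\varepsilon)^\circ$. In both $L$ and $L'$, the torus $S$ is central and is the connected centralizer of $\psi$. So $\psi$ is distinguished, hence even, in both. Thus $\varepsilon$ is central in both, and $L=L'$. Since $Z(L)^\circ=S$, the group $\Lambda/Q_L$ is the torsion subgroup of $Q/Q_L$, where $Q_L$ is spanned by the roots of $L$.

Work for the moment in one simple factor. Moving $s$ into the fundamental alcove identifies a basis of the roots of $L$ with a proper subset $D$ of the extended Dynkin diagram. Let $n_i$ be the marks of its nodes $\beta_i$, and $d=\gcd\{n_i:i\notin D\}\le6$. Then $\Lambda/Q_L$ is cyclic of order $d$, generated by $\sum_{i\notin D}(n_i/d)\beta_i$, and this generator takes the value $e^{2\pi i/d}$ at $s$. So $s$ is a faithful character of $\Lambda/Q_L$, and for the same reason so is $s\varepsilon$. If $\varepsilon$ is nontrivial on $\Lambda$, then $\varepsilon=s^{d/2}$ there, and faithfulness of $s^{1+d/2}$ forces $d=4$. Consequently $y(\varepsilon)=-1$ implies that $y(s)$ has order $4$.

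Now let $y=\sum y_j$ be as in the statement, decomposed along the simple factors. We have $y(s)=1$, so each $y_j$ lies in $\Lambda$. Also $\la\nu_\cO,y\ra\notin\nZ$, so some $y_j(\varepsilon)=-1$, and this $y_j(s)$ has order $4$. The numbers $y_j(s)$ have order at most $6$ and product $1$, so a second one has order $4$.

It remains to see that a factor with $d=4$ is special. The possibilities for $L$ are $\mathsf A_3+\mathsf A_1$ in $\mathsf F_4$; $2\mathsf A_3+\mathsf A_1$ in $\mathsf E_7$; and $2\mathsf A_3+\mathsf A_1$, $\mathsf D_5+\mathsf A_3$, $\mathsf A_7+\mathsf A_1$ in $\mathsf E_8$. Give long roots squared length $2$. In the three groups, $|\nu_\cO|^2\le|\rho_L|^2$ is at most $11/2$, $21/2$ and $85/2$ respectively. Evaluation on the fundamental coweights shows that $\la\rho,x\ra$ is at least $5|x|$, $11|x|$ and $20|x|$ respectively for dominant $x$. Hence $2\nu_\cO\le\rho$.
\end{proof}

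\subsection{Spectral measures}
Give $K$ volume $1$, let $\phi_t$ be the spherical function, and write $\hat f(t)=\int f\phi_t$ for the Satake transform. For a dominant cocharacter $x$, let $f_x$ be the characteristic function of $K\varpi^xK$. We use $\lesssim$ for an inequality valid up to a factor polynomial in $|x|$. The functions $\hat f_x(t)=\vol(K\varpi^xK)\phi_t(\varpi^x)$ depend on $F$ only through $q$, and the standard estimates \cite{Mac} give
\begin{equation}\label{est}
\vol(K\varpi^xK)\asymp q^{2\la\rho,x\ra},\qquad|\hat f_x(t)|\lesssim q^{\la\rho+\re t,x\ra},\qquad\hat f_x(q^\mu)\ge q^{\la\rho+\mu,x\ra},
\end{equation}
uniformly in $t$ and in dominant $\mu$.

A $K$-fixed vector $u$ of a unitary representation $\Pi$ has a $W$-invariant spectral measure $m$ on $\check T$, determined by $\la\Pi(f)u,u\ra=\int\hat f\,dm$. As $u$ runs over a total subset of $\Pi^K$, the union of the supports of these measures is dense in $\{t:\pi(t)\prec\Pi\}$.

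\begin{lemma}\label{chh}
Let $\mu$ be dominant and symmetric. If $|\int\hat f_x\,dm|\lesssim q^{\la\rho+\mu,x\ra}$ for all dominant $x$, then $\re t\le\mu$ on $\supp m$.
\end{lemma}
\begin{proof}
Let $f\ge0$ be in the spherical Hecke algebra. The $n$-th convolution power of $f^**f$ is a nonnegative combination of the $f_x$ with $|x|=O(n)$. By (\ref{est}) and the symmetry of $\mu$,
$$\int|\hat f|^{2n}dm\ll n^{O(1)}\hat f(q^\mu)^{2n}.$$
So $|\hat f(t)|\le\hat f(q^\mu)$ for $t\in\supp m$. This applies to the character $\chi_x$ of the irreducible representation of $\check G$ of highest weight $x$, whose inverse Satake transform is nonnegative \cite{Ka,Lu83}.

By orthogonality, the function $t\mapsto\chi_x(t^n)$ is a combination of characters $\chi_y$, $y\le nx$, with coefficients bounded independently of $n$. Hence $|\chi_x(t^n)|\ll n^{O(1)}q^{n\la\mu,x\ra}$ on $\supp m$. Since $\limsup|\chi_x(t^n)|^{1/n}=q^{\la\re t,x\ra}$, we get $\la\re t,x\ra\le\la\mu,x\ra$.
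\end{proof}

We return to the pair $H\subset G$. Let $\xi$ be a unit spherical vector of $\pi(t)$. For $g\in G(F)$ define a spherical vector of $\Pi(t)$ by
$$u_g=\int_{K_H}\pi(t)(kg)\xi\,dk,\qquad\text{respectively}\qquad u_g(g')=\int_{H(F)}1_{gK_G}(h^{-1}g')\,\pi(t)(h)\xi\,dh,$$
for restriction and induction. Since $\xi$ is cyclic, the $u_g$ are total among the spherical vectors. Let $m_g$ be the spectral measure of $u_g$. For dominant cocharacters $x$ of $H$ and $y$ of $G$, put
$$n_g(x,y)=\vol\{h\in K_H\varpi^xK_H:\ g^{-1}hg\in K_G\varpi^yK_G\}.$$
Unfolding the inner products gives, in the two cases,
\begin{equation}\label{moments}
\int\hat f_x\,dm_g=\sum_yn_g(x,y)\phi_t(\varpi^y),\qquad\int\hat f_y\,dm_g=\sum_xn_g(x,y)\phi_t(\varpi^x).
\end{equation}
Multiplication by elements of a compact set moves the Cartan projection a bounded distance. Thus $n_g(x,y)=0$ unless $|y-x^G|\le C_g$, and both sums are finite. In particular $m_g$ depends weakly continuously on $t$, and we obtain the following.

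\begin{lemma}\label{limit}
If a closed set contains $\Sigma(t)$ for all $t$ in a dense subset of $A_\cO$, then it does so for all $t\in A_\cO$.
\end{lemma}

\section{The real part of the spectrum, part 1: local estimates}
\subsection{The upper bound and its converse}
\begin{lemma}\label{shortest}
The vector $\mu(\cO)$ exists and is dominant and symmetric.
\end{lemma}
\begin{proof}
Since $\mathfrak h\subset\mathfrak g$, we have $\la\rho_H,x^H\ra\le\la\rho_G,x^G\ra$. Together with $\nu\le\rho_J$ this shows that $\rho_{J'}$ is a solution. Adding a positive multiple of a simple root preserves solutions, so the shortest solution is dominant. Replacing $x$ by $-x$ shows that the set of solutions is stable under $-w_0$, so the shortest one is symmetric.
\end{proof}

\begin{proof}[Proof of proposition \ref{A}]
Put $\mu=\mu(\cO)$. For restriction, (\ref{est}), (\ref{moments}) and (\ref{R}) give
$$\Big|\int\hat f_x\,dm_g\Big|\lesssim q^{2\la\rho_H,x\ra+\la\nu-\rho_G,x^G\ra}\le q^{\la\rho_H+\mu,x\ra}.$$
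For induction we use (\ref{I}) instead:
$$\Big|\int\hat f_y\,dm_g\Big|\lesssim\sum_{|x^G-y|\le C_g}q^{\la\rho_H+\nu,x\ra}\lesssim q^{\la\rho_G+\mu,y\ra}.$$
Part (a) now follows from lemmas \ref{chh} and \ref{shortest}.

Suppose $K_H\subset K_G$. Then $n_1(x,y)$ equals $\vol(K_H\varpi^xK_H)$ if $y=x^G$ and vanishes otherwise. So $m_1$ has mass $1$ and $\Sigma(t)\ne\emptyset$. Let $t=q^\nu$ and suppose that $\re t'=\mu'$ throughout $\Sigma(t)$. All terms in (\ref{moments}) are now nonnegative. Bounding the right sides below and the left sides above by (\ref{est}), we find
$$q^{2\la\rho_H,x\ra+\la\nu-\rho_G,x^G\ra}\lesssim q^{\la\rho_H+\mu',x\ra},\qquad\text{respectively}\qquad q^{\la\rho_H+\nu,x\ra}\lesssim q^{\la\rho_G+\mu',x^G\ra}.$$
Passing to large multiples of $x$ shows that $\mu'$ solves (\ref{R}), respectively (\ref{I}). Thus $|\mu'|\ge|\mu|$. As $\mu'\le\mu$ by (a), we have $\mu'=\mu$.
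\end{proof}

\section{The real part of the spectrum, part 2: the global argument}
\subsection{The Burger--Sarnak method over a global field}
We need the results of \cite{BLS,BS,CU} for reductive groups and in positive characteristic, so we include a proof along the same lines. In this subsection $\Bbbk$ is any global field and $S$ is a finite set of finite places. Write $[G]=G(\Bbbk)\backslash G(\nA)$ and $G_S=\prod_{v\in S}G(\Bbbk_v)$, and let $R$ denote right translation.

\begin{lemma}\label{BS}
For split connected reductive groups $H\subset G$ over $\Bbbk$,
$$L^2([G])|_{H_S}\prec L^2([H])\qquad\text{and}\qquad\Ind_{H_S}^{G_S}L^2([H])\prec L^2([G]).$$
\end{lemma}
\begin{proof}
\textbf{Restriction:} Let $Z$ be the connected center of $G$, and give $Y=Z(\nA)\backslash[G]$ volume $1$. It suffices to treat functions with a fixed unitary character of $Z(\nA)$. Let $\varphi$ be such a function which is continuous, compactly supported modulo $Z(\nA)$, and fixed by an open subgroup of $G_S$. Let $\eta\in C_c([H])$. For $g\in G(\nA^S)$ put $\varphi_g(h)=\eta(h)\varphi(hg)$. For $b\in H_S$,
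\begin{equation}\label{coef}
\la R(b)\varphi_g,\varphi_g\ra=\int_{[H]}\eta(hb)\overline{\eta(h)}\,\Psi_b(hg)\,dh,\qquad\Psi_b=(R(b)\varphi)\overline\varphi\in C_c(Y).
\end{equation}
As $b$ ranges over a compact set, only finitely many $\Psi_b$ occur.

By weak approximation, $G(\nA^S)$ acts ergodically on $Y$. The Alaoglu--Birkhoff ergodic theorem gives finitely supported probability measures $p_n$ on $G(\nA^S)$ such that $R(p_n)\Psi_b\to\int_Y\Psi_b$ in $L^2(Y)$ for all these $b$. The functions $R(p_n)\Psi_b$ are fixed by a common open subgroup of $G_S$. So after convolving $p_n$ with one probability density in $C_c(G(\nA^S))$, the convergence is locally uniform. The $p_n$-averages of (\ref{coef}) then tend to $\la R(b)\eta,\eta\ra\la R(b)\varphi,\varphi\ra$. Since $[H]$ has finite volume modulo the center, $\eta$ can be chosen to make the first factor arbitrarily close to $1$ on our compact set.

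\textbf{Induction:} Put $D=G_S\times H(\nA^S)$. This is a closed subgroup of $G(\nA)$ with $D\cap G(\Bbbk)=H(\Bbbk)$, and the induced representation is $L^2(H(\Bbbk)\backslash D)$. Let $f\in C_c(D)$. Choose a Borel section $\sigma$ of $G(\nA^S)\to D\backslash G(\nA)$, defined on a set $\Omega$ of positive finite measure and with values in a small neighborhood of $1$. Define $\tilde f(d\sigma(\omega))=f(d)\vol(\Omega)^{-1/2}$, and $\tilde f=0$ elsewhere. The diagonal matrix coefficient of $\sum_{\gamma\in G(\Bbbk)}\tilde f(\gamma\,\cdot)$ at $b\in G_S$ is
$$\sum_{\gamma\in G(\Bbbk)}\int_{G(\nA)}\tilde f(\gamma gb)\overline{\tilde f(g)}\,dg.$$
For $b$ in a compact set, only a fixed finite set of $\gamma$ can contribute. As $D$ is closed, only those in $H(\Bbbk)$ remain once the neighborhood is small enough. The sum is then the diagonal coefficient of $\sum_{\gamma\in H(\Bbbk)}f(\gamma\,\cdot)$. These vectors are dense in $L^2(H(\Bbbk)\backslash D)$.
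\end{proof}

\subsection{Function fields}
Here $H\subset G$ are split over $\mathbb F_q$, and the global field is $\mathbb F_q(z)$. At a place $v$, real parts are taken with respect to $q_v=q^{\deg v}$.

\begin{lemma}[cf. \cite{ST,CH}]\label{weights}
If $v\ne w$ and $\pi(t_v)\boxtimes\pi(t_w)\prec L^2([J'])$, then $\re t_v=\re t_w$.
\end{lemma}
\begin{proof}
The conclusion is a closed condition. By the spectral decomposition \cite{MW}, it suffices to check it for constituents of representations induced from cuspidal representations of Levi subgroups $M$. Twisting by a character of $M(\nA)/M(\nA)^1$ adds the same central vector to the real part at every place. So we need only treat a cuspidal representation of $M$ with central character of finite order, unramified at $v$ and $w$.

Fix an isomorphism $\iota:\overline{\mathbb Q}_\ell\cong\nC$. V. Lafforgue \cite{VL} attaches to this representation a semisimple $\check M(\overline{\mathbb Q}_\ell)$-valued Galois representation, unramified at $v$ and $w$, whose Frobenius classes there are the Satake parameters. Compose it with an algebraic representation of $\check M$. Each irreducible constituent is a constant-field twist of one with determinant of finite order, and so is $\iota$-pure by L. Lafforgue \cite[Th\'eor\`eme VII.6]{LL}. The multiset of weights is therefore the same at $v$ and $w$. These multisets determine the real part.
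\end{proof}

\begin{lemma}\label{ff}
Over $\mathbb F_q((z))$ we have $\re t'=\mu(\cO)$ for all $t\in A_\cO$ and $t'\in\Sigma(t)$.
\end{lemma}
\begin{proof}
By lemma \ref{limit} we may assume $t=sq^\nu$, with $s$ of finite order and centralizing $\psi$. Let $v$ be the place $z=0$, and let $w\ne v$ have degree divisible by the order of $s$.

Kazhdan and Okounkov \cite[Theorem 2]{KO} determine the spectrum of the unramified Hecke operators on the Borel Eisenstein part of $L^2([J])$. It contains the system of Satake parameters $(t^{\deg u})_u$ for every $t\in A_\cO$. As they note, for the field $\mathbb F_q(z)$ this already follows from the work of Prasad \cite{Pr}. In particular $\pi(t)\boxtimes\pi(q_w^\nu)\prec L^2([J])$ at the places $v,w$. By lemma \ref{BS},
$$\Pi(t)\boxtimes\Pi(q_w^\nu)\prec L^2([J']).$$
Both $\Sigma(t)$ and $\Sigma(q_w^\nu)$ are nonempty, and by lemma \ref{weights} each point of one has the same real part as each point of the other. So $\re$ is constant on both. Its value is $\mu(\cO)$ by proposition \ref{A}(b) at $w$.
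\end{proof}

\subsection{Transfer to characteristic zero}
Return to the number field $\Bbbk$, and spread $H\subset G$ and their tori out over its ring of integers with finitely many primes inverted. Proposition \ref{B} follows from lemma \ref{ff} and the next statement.

\begin{lemma}\label{transfer}
Let $F=\Bbbk_v$ have residue field $\kappa$ of sufficiently large characteristic, and let $F'=\kappa((z))$. For every $t\in A_\cO$, the sets $\Sigma(t)$ for $F$ and $F'$ coincide.
\end{lemma}
\begin{proof}
By (\ref{moments}), it is enough to show that the set of functions $\{n_g(\cdot,\cdot)\}$ is the same whether $g$ runs over $G(F)$ or $G(F')$.

Use the Denef--Pas language, with constants from the integers of $\Bbbk$. The set whose volume is $n_g(x,y)$ is definable with parameters $g,x,y$. Up to the factor $|H(\kappa)|q^{-\dim H}$, its volume is computed by an invariant differential form. By the integration and specialization theorems of Cluckers and Loeser \cite{CL} (see also \cite{CGH}), this volume is a constructible motivic function of $(g,x,y)$. This means that, in large residue characteristic, it is given by one expression, independent of the field, built by sums and products from: rational functions of $q$; definable $\nZ$-valued functions $a$; the powers $q^a$; and the cardinalities of definable families of subsets of powers of $\kappa$.

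Apply Pas's elimination of valued field quantifiers \cite{Pas} to the finitely many formulas involved. We obtain polynomials $P_1,\dots,P_r$ such that $n_g(x,y)$ depends only on $\kappa$, $x$, $y$ and
$$\vartheta(g)=\big(\mathrm{ord}\,P_i(g),\ \overline{\mathrm{ac}}\,P_i(g)\big)_{1\le i\le r}.$$
The image of $\vartheta$ on $G$ is defined by a formula with no free valued field variables. Eliminating quantifiers once more shows that $\vartheta(G(F))=\vartheta(G(F'))$ in large residue characteristic.
\end{proof}

\section{The spectrum is of Arthur type}
In this section $F$ has characteristic zero.

\subsection{Coroots that are constant on a component}
\begin{lemma}\label{constant}
Let $t\in A_\cO$ and $g\in G(F)$, and let $V$ be an irreducible component of the Zariski closure of $\supp m_g$. Suppose that a coroot $\beta$ of $J'$ takes a constant value $c\in\mathbb R_{>0}\setminus q^\nZ$ on $V$. Then there is a homomorphism $\varphi:SL_2\to J$ with the following properties.
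\begin{enumerate}[(i)]
\item It is $G(F)$-conjugate to a root homomorphism of $J'$ whose coroot lies in $W\beta$.
\item Its diagonal cocharacter $y$ lies in $T_J$ and satisfies $y(t)\in c^{\pm1}q^\nZ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed the smooth vectors of $\pi(t)$ in an unnormalized principal series $\Ind_B^J\chi$, where $B$ is a Borel subgroup of $J$. After replacing $t$ by a conjugate we have $\chi(\varpi^y)=q^{-\la\rho_J,y\ra}y(t)$. For both operations, $u_g$ then lies in a smooth $J'(F)$-subrepresentation of
$$\cM=\ind_{B(F)}^{G(F)}\chi,$$
where $\ind$ is compact induction. We first locate a copy of a principal series of $SL_2$ in a Jacquet module of $\cM$, and then compute its parameter by Mackey theory.

\textbf{Reduction to a simple root:} Let $\mathcal N$ be the module generated by $u_g$ under the Iwahori--Hecke algebra of $J'$. It is finitely generated over the Bernstein subalgebra $\mathcal A=\nC[\check T]$, which has basis $\theta_x$ \cite{Lu89}. Its annihilator in the center $\mathcal A^W$ is the ideal of $\supp m_g$. So some $W$-translate of $V$ lies in $\supp_{\mathcal A}\mathcal N$, and any such translate is an irreducible component of that support.

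For a simple root $\alpha$, the intertwining element $\iota_\alpha$ satisfies
$$\iota_\alpha a=s_\alpha(a)\iota_\alpha\quad(a\in\mathcal A),\qquad\iota_\alpha^2=(q-\theta_{\alpha^\vee})(q-\theta_{-\alpha^\vee}).$$
If $a$ kills $\mathcal N$, so does $s_\alpha(a)\iota_\alpha^2$. Hence if a translate $V'$ lies in the support, so does $s_\alpha V'$, unless $\alpha^\vee$ is identically $q^{\pm1}$ on $V'$.

Consider pairs $(V',\beta')$, where $V'$ is a translate of $V$ in the support and $\beta'\in W\beta$ is a positive coroot with a constant value in $c^{\pm1}q^\nZ$ on $V'$. If $\beta'$ is not simple, choose $s_\alpha$ lowering its height. Then $(s_\alpha V',s_\alpha\beta')$ is another such pair, unless $\alpha^\vee=q^{\pm1}$ on $V'$, in which case $(V',s_\alpha\beta')$ is one. So we may take $\beta'=\alpha^\vee$ simple, with value $c'\in c^{\pm1}q^\nZ$.

A minimal prime of $\mathcal N$ is an associated prime, so there is $u\ne0$ in $\mathcal N$ with $\theta_{\alpha^\vee}u=c'u$. Let $N$ be the unipotent radical of the parabolic subgroup of $J'$ of semisimple rank one attached to $\alpha$, and let $SL_2\to J'$ be the root homomorphism. Iwahori-fixed vectors inject into the Jacquet module $\cM_N$, compatibly with $\theta_{\alpha^\vee}$ and $T_{s_\alpha}$. Under the Iwahori--Hecke algebra of $SL_2$, the image of $u$ generates the principal series module with parameter $c'$, which is irreducible because $c'>0$ and $c'\ne q^{\pm1}$. By \cite{Bo}, $\cM_N$ contains the irreducible unramified principal series $\tau$ of $SL_2(F)$ with parameter $c'$.

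\textbf{Reduction to one orbit:} The group $P=SL_2\ltimes N$ acts on $X=B\backslash G$, and $\cM$ is the space of compactly supported sections of an equivariant line bundle on $X(F)$. By Rosenlicht's theorem, $X$ has a finite filtration by $P$-stable open subsets whose strata $Y$ have geometric quotients $Y/P$. Taking $N$-coinvariants is exact, so $\tau$ embeds in the coinvariants of the sections over one stratum.

These coinvariants are the compactly supported sections of a sheaf on $(Y/P)(F)$, whose stalks are the coinvariants of the sections over the fibers \cite{BZ}. Being irreducible, $\tau$ embeds in one stalk. The $F$-points of a fiber form a disjoint union of open $P(F)$-orbits, so we may pass to one orbit, say that of $B\gamma$. Let $R\subset P$ be its stabilizer and $\bar R$ the image of $R$ in $SL_2$. The character $r\mapsto\chi(\gamma r\gamma^{-1})$ is trivial on the unipotent group $R\cap N$. Therefore
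\begin{equation}\label{embed}
\tau\subset\ind_{\bar R(F)}^{SL_2(F)}\chi',\qquad\chi'(\bar r)\in\chi(\gamma r\gamma^{-1})\,q^\nZ,
\end{equation}
the power of $q$ being a modulus character.

\textbf{The stabilizer:} The group $\bar R$ is solvable. Suppose $\dim\bar R\le1$. Then $\bar R(F)$ preserves a function $b$ on the vertices of the tree of $SL_2(F)$. Namely, $b$ is the distance to a vertex if $\bar R(F)$ is compact, the distance to an apartment if $\bar R^\circ$ is a split torus, and a Busemann function decreasing towards the fixed end if $\bar R^\circ$ is a nontrivial unipotent group.

By (\ref{embed}), the spherical vector of $\tau$ is a function on the even vertices, supported on finitely many $\bar R(F)$-orbits. It is an eigenfunction for summation over the vertices at distance two. Choose $a$ in its support with $b(a)$ maximal, and $a'$ at distance two from $a$ with $b(a')=b(a)+2$. The function vanishes at $a'$ and at every vertex at distance two from $a'$ other than $a$. This contradicts the eigenvalue equation at $a'$.

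So $\bar R$ is a Borel subgroup. Moving our point within its orbit, we may assume that $\bar R$ is the standard Borel subgroup $B_0$ and that $R$ contains its diagonal torus. Grade $\mathfrak n$ by this torus, and let $N_0$ be its centralizer in $N$. The Lie algebra of $R$ meets $e_\alpha+\mathfrak n_2$. By $\mathfrak{sl}_2$-theory $[\mathfrak n_0,e_\alpha]=\mathfrak n_2$, so the $N_0$-orbit of $e_\alpha$ is open in this affine space. It is also closed, as $N_0$ is unipotent. Unipotent groups have trivial Galois cohomology, so after conjugating by $N_0(F)$ we have $B_0\subset R$.

Let $\varphi$ be the conjugate of the root homomorphism by $\gamma$. Then $\varphi(B_0)\subset B$. For restriction, $\varphi$ takes values in $J=G$. For induction, $B_0$ fixes the point $H\gamma$ of the affine variety $H\backslash G$. As $B_0\backslash SL_2$ is complete, all of $SL_2$ fixes it, so again $\varphi$ takes values in $J$. Conjugate by $B(F)$ so that the diagonal cocharacter $y$ lies in $T_J$. It belongs to the coroot lattice, since $SL_2$ is simply connected. Hence $\la\rho_J,y\ra\in\nZ$, and (\ref{embed}) gives $y(t)\in c'^{\pm1}q^\nZ$.
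\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of proposition \ref{C}]
By lemma \ref{limit}, we may take $t$ as in lemma \ref{generic}. Fix $g$ and a component $V$ as in lemma \ref{constant}.

\textbf{Claim:} A coroot $\beta$ with a constant positive value $c$ on $V$ has $c\in q^\nZ$.

Otherwise lemmas \ref{constant} and \ref{generic} give a homomorphism $\varphi$ which is nontrivial in two special factors of $J$.

For restriction, the simple factor $H_0$ of $H$ containing $\beta$ then maps nontrivially to both of these factors. For $x\in\fa_{H_0}$, each of the two contributes at least $\frac12\la\rho_{H_0},x^{H_0}\ra$ to $\la\rho_G-\nu,x^G\ra$, and the other factors contribute nonnegative amounts. So $0$ solves (\ref{R}) for $H_0\subset G$. Points of $\Sigma(t)$ restrict to points of the unramified spectrum of $\pi(t)|_{H_0}$. By proposition \ref{A}(a), $|\beta|=1$ on $\Sigma(t)$. Thus $c=1$, a contradiction.

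For induction, $d\varphi$ takes values in a simple ideal $\mathfrak g_0$ of $\mathfrak g$. The ideal $\mathfrak h\cap\mathfrak g_0$ of $\mathfrak h$ contains both special factors. If $\mathfrak g_0$ were exceptional, ranks would force $\mathsf F_4\times\mathsf F_4\subset\mathsf E_8$, which is impossible since $\mathsf E_8$ is simply laced. So $\mathfrak g_0$ is classical, and the root vector $e=d\varphi(e_\alpha)$ has rank at most $2$ in its standard representation. The component of $e$ in a special factor is a limit of conjugates of $e$, so it too has rank at most $2$. But a nonzero nilpotent element of $\mathsf F_4$, $\mathsf E_7$ or $\mathsf E_8$ has rank at least $6$ in every nontrivial representation. This proves the claim.

Since $\re$ is constant on $\Sigma(t)$, the absolute values of the coroots on $\Sigma(t)$ form a finite set $E$. Remove from $V$ the hypersurfaces $\beta=a$, for $a\in E$ and $\beta$ nonconstant on $V$. The points of $\supp m_g$ in the remaining open set are Zariski dense in $V$. At such a point, a coroot with positive value is constant on $V$, so its value is in $q^\nZ$. By proposition \ref{integral}, these points are of Arthur type.

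Their real part is $\mu(\cO)$, so $\mu(\cO)=\nu_{\cO'}$ for an orbit $\cO'$, and they lie in $Z_{\cO'}$. (Such points do exist when $K_H\subset K_G$, and $\mu(\cO)$ does not depend on the place.) As $Z_{\cO'}$ is Zariski closed, it contains every $V$ and hence $\Sigma(t)$. Lemma \ref{Z} now gives $\Sigma(t)\subset A_{\cO'}$.
\end{proof}

This establishes parts (1) and (2) of theorem \ref{main}.

\section{The classical group case}
\subsection{The remaining places}
We use Clozel's argument once more, now over $\Bbbk$, to compare an arbitrary place with one where the answer is known.

\begin{proof}[Proof of theorem \ref{main}(3)]
Let $t\in A_\cO$ be a parameter at the finite place $v$, and let $w\ne v$ be a place where part (2) holds.

\textbf{Globalization:} We claim that $\pi(t)\boxtimes\pi(t_w)\prec L^2([J])$ for some $t_w$ of Arthur type $\cO$ at $w$. We may treat each factor of $J$ separately. Write $[m]$ for the $m$-dimensional representation of $SL_2(\nC)$. The pair $(s,\psi)$ factors through a Levi subgroup $\prod_iGL_{m_i}\times\check J_0$, where $J_0$ is absent for a general linear factor. On $GL_{m_i}$ it is a unitary scalar times $[m_i]$. On $\check J_0$ it is a sum of distinct representations $(\pm1)\otimes[n_j]$, each orthogonal or symplectic according as $\check J_0$ is.

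Globalize the scalars by characters $|\det|^{ir}$. Globalize the signs by characters $\eta_j\in\{1,\eta\}$, where $\eta$ is a quadratic Hecke character, unramified at $v$ and $w$ and nontrivial at $v$. Then $\boxplus_j\,\eta_j\boxtimes[n_j]$ is a discrete global parameter for $J_0$. Its sign character is trivial, since no symplectic root numbers occur. At each place take a member of the local packet with trivial character, unramified at $v$, $w$ and almost all other places \cite[Proposition 7.4.1]{Ar}. Their product is in the discrete spectrum by \cite[Theorem 1.5.2]{Ar}. Unitary Eisenstein series now give the claim.

\textbf{Comparison of the two places:} Choose $t_w'\in\Sigma(t_w)\subset A_{\cO'}$, and let $\sigma\prec\Pi(t)$ be irreducible. By lemma \ref{BS}, $\sigma\boxtimes\pi(t'_w)\prec L^2([J'])$. By \cite{Ar,MW89,MW}, this space is a finite sum of subspaces $L^2_\lambda$, indexed by the partition $\lambda$ of the Arthur $SL_2$ (one partition for each factor). So $\sigma\boxtimes\pi(t'_w)$ is weakly contained in a single $L^2_\lambda$.

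An unramified member of a local packet has the Satake parameter attached to its Arthur parameter \cite[Proposition 6.4]{Mo}. Two closed conditions therefore hold on the unramified spectrum of $L^2_\lambda$ at any finite place:
\begin{enumerate}[(i)]
\item The parameter lies in $Z_{\cO''}$ for some orbit $\cO''$ with partition $\lambda$.
\item In the standard representation, its real part is a union of strings $\epsilon_i+\frac{\lambda_i-1}2,\dots,\epsilon_i-\frac{\lambda_i-1}2$ with $|\epsilon_i|\le\delta<\frac12$. Here $\delta$ is the bound of Luo, Rudnick and Sarnak \cite{LRS}.
\end{enumerate}
The real part of $t'_w$ has half-integral entries. So all $\epsilon_i$ vanish at $w$, and $\lambda$ is the partition of $\cO'$.

Now let $\sigma=\pi(t')$ be unramified, and measure lengths by the trace forms of the standard representations. With $\cO''$ as in (i), lemma \ref{Z} and proposition \ref{A}(a) give
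$$|\nu_{\cO'}|=|\nu_{\cO''}|\le|\re t'|\le|\nu_{\cO'}|.$$
Hence $t'\in A_{\cO''}$ and $\re t'=\nu_{\cO'}$, so $\cO''=\cO'$.
\end{proof}

\begin{remark}
The argument also constrains the ramified spectrum in the classical case. Every irreducible $\sigma\prec\Pi(t)$ is weakly contained in $L^2_\lambda$, where $\lambda$ is the partition of $\cO'$.
\end{remark}

\subsection{Odd orthogonal groups}
To prove theorem \ref{odd} we must compute $\mu(\cO)$. For a partition $\lambda$ of $N$, let $h_1\ge h_2\ge\cdots$ be the positive numbers among all $\lambda_i-1,\lambda_i-3,\dots$, followed by zeros. These are the leading coordinates of $2\nu$, up to the sign of the last one for a very even orbit. Put $S(k)=h_1+\dots+h_k$ and $x_+=\max(x,0)$. The sequence attached to $\la\lambda_i-d\ra$ is $(h_k-d)_+$.

\begin{lemma}\label{part}
Let $1\le k\le N/2$. Then $h_k\ge\lambda_1+1-2k$. If this inequality is strict, then $h_k\le N/2+1-k$, and equality here implies $k>1$ and $h_{k-1}=h_k$.
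\end{lemma}
\begin{proof}
The first assertion is clear, and so is the second if $h_k=0$. Suppose $y=h_k\ge1$ and $y>\lambda_1+1-2k$. Then at least two parts exceed $y$. Counting the entries that are at least $y$ gives
$$2k\le\sum_{\lambda_i>y}2\Big\lfloor\frac{\lambda_i-y+1}2\Big\rfloor\le N-2(y-1).$$
In case of equality, there are exactly $k$ such entries, and each of these parts contributes an entry equal to $y$.
\end{proof}

\begin{proof}[Proof of theorem \ref{odd}]
Write $h'$ and $S'$ for the data of the asserted type, and double all inequalities. Both sides of (\ref{R}) and (\ref{I}) are linear on the cones cut out by $x_i=\pm x_j$ and $x_i=0$. So it suffices to test $x$ with entries in $\{0,\pm1\}$. The value of $2\rho$ on the dominant conjugate of such a vector is $k(n-1-k)$ for $SO_n$, if there are $k$ nonzero entries. It is $i(n-i)+j(n-j)$ for $GL_n$, if there are $i$ entries $1$ and $j$ entries $-1$.

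A solution $\mu$ is the shortest one if it is a nonnegative combination of vectors $x^{J'}$ at which equality holds, since then $(\mu'',\mu)\ge|\mu|^2$ for every solution $\mu''$. In particular, suppose the inequalities read $S'(k)\ge a_1+\dots+a_k$, that $a_1\ge\dots\ge a_l>0$, and that no later partial sum exceeds the $l$-th. Then the shortest solution is $(a_1,\dots,a_l,0,\dots,0)$.

\textbf{Cases (1) and (2):} The difference $\la2\rho_G,x^G\ra-\la4\rho_H,x^H\ra$ equals $(i-j)^2$ and $2k$ respectively. Since $\nu\le\rho_H$, the vector $0$ is a solution.

\textbf{Case (3):} Let $x$ have $i$ nonzero entries in the factor $SO_a$ and $j$ in $SO_b$. Using $\nu\le\rho$ on the first factor, it suffices to show
$$S'(i+j)\ge S(j)-ja+i(a-b+2j-i-1),\qquad h'_l=(h_l-a)_+.$$
By lemma \ref{part}, $h_l\le b+1-2l$ for $l\le b/2$. Therefore
$$S'(j)-S(j)+ja=\sum_{l=1}^j(a-h_l)_+\ge\sum_{l=j-i+1}^j(a-b-1+2l)=i(a-b+2j-i),$$
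where any terms with $l\le0$ are negative because $a\le b$. This proves the inequality. Equality holds in (\ref{I}) when $i=0$ and $h'_j>0$. Such $j$ are less than $b/2$, so the sign of a last coordinate plays no role.

\textbf{Case (5):} Here $a_k=2h_k-(2n+3-2k)$. By lemma \ref{part} with $N=2n+1$, we have $(a_k)_+=(2\lambda_1-2n-1-2k)_+$. This is the sequence of $\la2\lambda_1-2n-2\ra$.

\textbf{Case (6):} Here $a_k=h_k-(n-m)$ is decreasing, so $h'_k=(a_k)_+$. For even $m$, lemma \ref{part} and $\lambda_1\le n-1$ give $h'_{m/2}=0$, so again no sign intervenes.

In the two remaining cases $N=2n$. Put $c=(\lambda_1-n)_+$. By lemma \ref{part},
\begin{equation}\label{two}
h_k=\lambda_1+1-2k\quad(k\le c),\qquad h_k\le n+1-k\quad(c<k\le n),
\end{equation}
and equality in the second range implies $h_{k-1}=h_k$.

\textbf{Case (7):} Assume $\lambda_1\ge\tau_1$ and put $d=2n-\lambda_1$. Since $\lambda_i+\tau_j\le2n$ for $i>1$, the asserted type is $\la\tau_j-d\ra$. We have $a_k=h_k(\lambda)+h_k(\tau)-(2n+1-2k)$. For $k\le c$ this equals $h_k(\tau)-d$. For $k>c$, the second part of (\ref{two}) applies to both partitions. Hence $h_k(\tau)\le d$ and $a_k\le1$, and $a_k=1$ implies $a_{k-1}=-1$. The shortest solution is thus $(h_k(\tau)-d)_+$.

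\textbf{Case (4):} The asserted type is $\la c\ra$. Let $x$ have $i$ entries $1$ and $j$ entries $-1$, where we may assume $i\le j$, and put $k=i+j$. Inequality (\ref{R}) reads
$$S'(i)+S'(\min(j,n-j))\ge S(k)-kn+2ij=\sum_{l=1}^kb_l-\frac{(j-i)^2}2,\qquad b_l=h_l-n+l-\tfrac12.$$
By (\ref{two}), $b_l=c-l+\frac12$ for $l\le c$. For $l>c$, either $b_l\le-\frac12$, or $b_l=\frac12$ and $b_{l-1}=-\frac12$.

If $k\le c$, the right side is $i(c-i)+j(c-j)$. The inequality then holds, with equality for $i=j\le c/2$. If $k>c$, the right side is an integer at most $(c^2-(j-i)^2)/2$, and the left side is at least $2S'(i)$. For $i\le c/2$ we have $j-i>c-2i$, so the right side is at most $2i(c-i)=2S'(i)$. For $i>c/2$ we have $2S'(i)=\lfloor c^2/2\rfloor$, which again suffices.

Theorem \ref{main}(3) now gives theorem \ref{odd} in all seven cases.
\end{proof}

\addcontentsline{toc}{section}{Bibliography}
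\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}\small
\bibitem{Ar} J. Arthur. \emph{The Endoscopic Classification of Representations: Orthogonal and Symplectic Groups}. AMS Colloquium Publications 61, 2013.
\bibitem{Ba} D. Barbasch. The unitary spherical spectrum for split classical groups. \emph{J. Inst. Math. Jussieu} 9 (2010).
\bibitem{BC09} D. Barbasch and D. Ciubotaru. Whittaker unitary dual of affine graded Hecke algebras of type E. \emph{Compos. Math.} 145 (2009); arXiv:0708.4036.
\bibitem{BC13} D. Barbasch and D. Ciubotaru. Unitary equivalences for reductive $p$-adic groups. \emph{Amer. J. Math.} 135 (2013).
\bibitem{BM} D. Barbasch and A. Moy. A unitarity criterion for $p$-adic groups. \emph{Invent. Math.} 98 (1989); Reduction to real infinitesimal character in affine Hecke algebras. \emph{J. Amer. Math. Soc.} 6 (1993).
\bibitem{BK} Y. Benoist and T. Kobayashi. Tempered reductive homogeneous spaces. \emph{J. Eur. Math. Soc.} 17 (2015).
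\bibitem{BZ} J. Bernstein and A. Zelevinsky. Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field. \emph{Russian Math. Surveys} 31 (1976).
\bibitem{Bo} A. Borel. Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup. \emph{Invent. Math.} 35 (1976).
\bibitem{BLS} M. Burger, J.-S. Li and P. Sarnak. Ramanujan duals and automorphic spectrum. \emph{Bull. Amer. Math. Soc.} 26 (1992).
\bibitem{BS} M. Burger and P. Sarnak. Ramanujan duals II. \emph{Invent. Math.} 106 (1991).
\bibitem{Ci} D. Ciubotaru. The unitary $I$-spherical dual for split $p$-adic groups of type $F_4$. \emph{Represent. Theory} 9 (2005).
\bibitem{CH} D. Ciubotaru and M. Harris. On the generalized Ramanujan and Arthur conjectures over function fields. arXiv:2311.15300.
\bibitem{Cl04} L. Clozel. Combinatorial consequences of Arthur's conjectures and the Burger--Sarnak method. \emph{Int. Math. Res. Not.} (2004), no. 11.
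\bibitem{Cl07} L. Clozel. Spectral theory of automorphic forms. In \emph{Automorphic Forms and Applications}, IAS/Park City Math. Ser. 12, 2007.
\bibitem{CU} L. Clozel and E. Ullmo. \'Equidistribution des points de Hecke. In \emph{Contributions to Automorphic Forms, Geometry, and Number Theory}, Johns Hopkins University Press, 2004.
\bibitem{CGH} R. Cluckers, J. Gordon and I. Halupczok. Integrability of oscillatory functions on local fields: transfer principles. \emph{Duke Math. J.} 163 (2014).
\bibitem{CL} R. Cluckers and F. Loeser. Constructible motivic functions and motivic integration. \emph{Invent. Math.} 173 (2008); Constructible exponential functions, motivic Fourier transform and transfer principle. \emph{Ann. of Math.} 171 (2010).
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe. Almost $L^2$ matrix coefficients. \emph{J. Reine Angew. Math.} 387 (1988).
\bibitem{He} A. Hendrickson. The Burger--Sarnak method and operations on the unitary duals of classical groups. arXiv preprint, February 2020.
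\bibitem{Ka} S. Kato. Spherical functions and a $q$-analogue of Kostant's weight multiplicity formula. \emph{Invent. Math.} 66 (1982).
\bibitem{KL} D. Kazhdan and G. Lusztig. Proof of the Deligne--Langlands conjecture for Hecke algebras. \emph{Invent. Math.} 87 (1987).
\bibitem{KO} D. Kazhdan and A. Okounkov. On the unramified Eisenstein spectrum. arXiv:2203.03486.
\bibitem{LL} L. Lafforgue. Chtoucas de Drinfeld et correspondance de Langlands. \emph{Invent. Math.} 147 (2002).
\bibitem{VL} V. Lafforgue. Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale. \emph{J. Amer. Math. Soc.} 31 (2018).
\bibitem{LR} E. Lapid and J. Rogawski. On a result of Venkatesh on Clozel's conjecture. In \emph{Automorphic Forms and $L$-functions II: Local Aspects}, AMS, 2009.
\bibitem{LRS} W. Luo, Z. Rudnick and P. Sarnak. On the generalized Ramanujan conjecture for $GL(n)$. \emph{Proc. Sympos. Pure Math.} 66, part 2, 1999.
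\bibitem{Lu83} G. Lusztig. Singularities, character formulas, and a $q$-analog of weight multiplicities. \emph{Ast\'erisque} 101--102 (1983).
\bibitem{Lu89} G. Lusztig. Affine Hecke algebras and their graded version. \emph{J. Amer. Math. Soc.} 2 (1989).
\bibitem{LWW} C. Lutsko, T. Weich and L. Wolf. Polyhedral bounds on the joint spectrum and temperedness of locally symmetric spaces. arXiv preprint, 2024.
\bibitem{Mac} I. G. Macdonald. \emph{Spherical Functions on a Group of $p$-adic Type}. Ramanujan Institute, Madras, 1971.
\bibitem{Mo} C. M\oe glin. Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet d'Arthur. \emph{J. Lie Theory} 19 (2009).
\bibitem{MW89} C. M\oe glin and J.-L. Waldspurger. Le spectre r\'esiduel de $GL(n)$. \emph{Ann. Sci. \'Ecole Norm. Sup.} 22 (1989).
\bibitem{MW} C. M\oe glin and J.-L. Waldspurger. \emph{Spectral Decomposition and Eisenstein Series}. Cambridge University Press, 1995.
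\bibitem{OAI} OpenAI. Ramanujan--Arthur decompositions of cuspidal functions at full finite level. Preprint, github.com/openai/math, September 2026.
\bibitem{Pas} J. Pas. Uniform $p$-adic cell decomposition and local zeta functions. \emph{J. Reine Angew. Math.} 399 (1989).
\bibitem{Pr} A. Prasad. Almost unramified discrete spectrum for split groups over $\mathbb F_q(t)$. \emph{Duke Math. J.} 113 (2002); Almost unramified automorphic representations for split groups over $\mathbb F_q(t)$. \emph{J. Algebra} 262 (2003).
\bibitem{Ra} S. Raskin. Conjectures of Arthur and Ramanujan for unramified automorphic forms: announcement. Contribution to the 2026 ICM Proceedings, on joint work with D. Gaitsgory and V. Lafforgue.
\bibitem{Sa} Y. Sakellaridis. On the unramified spectrum of spherical varieties over $p$-adic fields. \emph{Compos. Math.} 144 (2008).
\bibitem{ST} W. Sawin and N. Templier. On the Ramanujan conjecture for automorphic forms over function fields I. Geometry. \emph{J. Amer. Math. Soc.} 34 (2021).
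\bibitem{Ve} A. Venkatesh. The Burger--Sarnak method and operations on the unitary dual of $GL(n)$. \emph{Represent. Theory} 9 (2005).
\end{thebibliography}
\end{document}
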